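\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\F}{\mathbb F}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\GammaL}{\Gamma\mathrm L}
\newcommand{\PGammaL}{\mathrm P\Gamma\mathrm L}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\syl}{\mathrm{Syl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gen}{\operatorname{genus}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}

\title[Strongly $p$-embedded subgroups]{A Characterization of
$\mathrm{PSL}_2(p^n)$ by a Strongly $p$-Embedded Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For odd $p$, we determine the finite groups with a strongly $p$-embedded
subgroup and abelian Sylow $p$-subgroups of rank at least three. The proof
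is independent of the classification of finite simple groups and makes no
further assumption about the strongly $p$-embedded subgroup. We deduce a
$p$-local characterization of $\PGL_3(p^n)$ for $n\ge3$.
\end{abstract}
\maketitle

Let $p$ be a prime and let $G_1=\PSL_2(p^n)$ act on the projective line.
Every non-trivial $p$-subgroup of $G_1$ fixes exactly one point. For
$p\ge5$, the same is true of $G_2=\Alt(2p)$ acting on the partitions of
$2p$ letters into two sets of size $p$. In both cases a point stabilizer is
\emph{strongly $p$-embedded}: it is a proper subgroup $H$ of order divisible
by $p$ such that $H\cap H^g$ is a $p'$-group for all $g\notin H$. For $p=2$,
the groups with such a subgroup were found by Bender \cite{Bender}, and the
classification of finite simple groups rests on his theorem. For odd $p$
the dependence has been the other way round, as the list is obtained from
the classification \cite[7.6.1]{GLS}. We give a direct proof of the odd
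analogue of Bender's theorem for abelian Sylow subgroups.

\begin{thmA}
Let $p$ be an odd prime, $G$ a finite group, $H$ a strongly $p$-embedded
subgroup of $G$ and $S\in\syl_p(H)$. If $S$ is abelian of rank $n\ge3$,
then $H=O_{p'}(G)N_G(S)$ and
\[\PSL_2(p^n)\le G/O_{p'}(G)\le\PGammaL_2(p^n).\]
\end{thmA}

The point of Theorem~A is that it uses neither the classification nor a
$\mathcal K$-group hypothesis (an assumption that certain sections have
known composition factors). Strongly $p$-embedded subgroups are the last
obstacle to identifying a group from its $p$-local structure, in particular
in the project on groups of local characteristic $p$ \cite{MSS,PPSS}. The
closest earlier work is that of Parker and Stroth \cite{PS}, who allow
non-abelian $S$. Their main theorem assumes that all proper subgroups are
$\mathcal K$-groups, that $O_{p'}(H)=1$, that $H$ meets every non-trivial
normal subgroup in a group of even order, and that involution centralizers
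in $H$ have $p$-rank at least two. In Theorem~A, the Sylow $p$-subgroups are
not assumed to intersect trivially, $H$ need not be $p$-local or
$p$-soluble, and $O_{p'}(H)$ is arbitrary. So, for these Sylow subgroups,
the theorem also rules out a strongly $p$-embedded $2$-local subgroup of a
simple group. This is the basic configuration in the uniqueness case of the
classification.

We prove Theorem~A by studying Galois covers of the affine line in
characteristic $p$. Among the covers whose group lies in no conjugate of
$H$ we choose one of least slope. Its ramification turns out to be rigid,
and this gives an element which is nearly a Singer cycle on $S$. Gluing
copies of this cover produces a one-parameter family, and so a projective
surface, on which the cosets of $H$ give disjoint divisors. The main
calculation shows that these divisors have non-negative self-intersection.
By the Hodge index theorem they are then fibres of a map to a curve, and
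the action on this curve identifies $G$.

Several of the methods are borrowed. Degeneration to \'etale tails comes
from Raynaud \cite{Ray1,Ray2}, and deforming a cover in order to lower its
conductor from Pries \cite{Pries}. We measure ramification by Kato's
refined Swan conductor \cite{Kato}, as in the theory of Hurwitz trees
\cite{Dang,Henrio}. Our use of capacity and of the Hodge index theorem is
modelled on work of Nori \cite{Nori}, Bost \cite{Bost}, and Bost and
Chambert-Loir \cite{BCL}. For the passage from disjoint divisors to a
fibration compare Totaro \cite{Totaro}.

The group $G_2$ shows that the condition $n\ge3$ is necessary. We do not
treat non-abelian Sylow subgroups, where the unitary and Ree groups occur.

Our starting point was the theorem of Astill and Parker \cite{AP}, which
recognizes $\SL_3(3)$ and $\mathrm M_{12}$ from two subgroups $\AGL_2(3)$.
They control a centralizer with the Feit--Thompson theorem on
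self-centralizing subgroups of order three, and note that this confines
their method to $p=3$. Theorem~A can take over this role.

\begin{thmB}
Let $q=p^n$ with $p$ odd and $n\ge3$. Let $A\cong B\cong\AGL_2(q)$ be the
stabilizers in $\PGL_3(q)$ of an incident point and line, and let
$S\in\syl_p(A\cap B)$. Suppose that $G$ is a finite faithful completion of
the amalgam $(A,B,A\cap B)$ and that $C_G(z)\le A$ for all
$1\ne z\in Z(S)$. Then $G\cong\PGL_3(q)$.
\end{thmB}

From now on $p$ is odd and $\F$ is an algebraic closure of $\F_p$. We write
$K$ for the field of Hahn series over $\F$ with real exponents. It is
algebraically closed and spherically complete, with residue field $\F$ and
$|K^*|=\mathbb R_{>0}$. A rational number is \emph{prime to $p$} if it is a
$p$-adic unit. The permutation group induced by $L$ on $\Delta$ is denoted
by $L^\Delta$.

\section{Preliminaries}

We begin with a lemma on linear groups and one on polynomials, and then
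collect the standard facts about covers. The first lemma refines an
integrality argument of Blichfeldt \cite{Blich}.

\begin{lemma}\label{singer}
Let $q=p^n$ with $n\ge3$. If a $p'$-subgroup $\Gamma$ of $\GL_n(p)$
contains a subgroup $\langle g\rangle$ of index $e<p$ in $\F_q^*$, then
$\Gamma\le\GammaL_1(q)$.
\end{lemma}

\begin{proof}
Suppose first that $q\ne27,81$, and lift $\Gamma$ to $\GL_n(\mathbb C)$.
The eigenvalues of $g$ are $\lambda_i=\lambda_0^{p^i}$. For $0<j<n$, the
order of $\lambda_j/\lambda_0$ is $N_j=\Phi_j/(\Phi_j,e)$, where
$\Phi_j=(q-1)/(p^{(j,n)}-1)$. The geometric mean of the absolute values of
the conjugates of $1-\lambda_j/\lambda_0$ is $1$ unless $N_j$ is a prime
power. In that case its logarithm is at most $\ell(N_j)$, where
$\ell(N)=(\log N)/(N-1)$. Let $\Sigma$ be the sum of the $\ell(N_j)$ for
which $N_j$ is a prime power. We claim that $\Sigma<0.33<\frac12\log2$.

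If $n=3$, then $N_j$ is a divisor of $p^2+p+1$ greater than $p+2$, so
$\Sigma\le2\ell(19)$. If $n=4$, then $N_2\ge7$ has an odd prime divisor
which does not divide $p+1$. As $N_1=N_3$ is a multiple of $N_2$ greater
than $p^2+1$, it is not a prime power, and $\Sigma\le\ell(7)$. If $n=5$,
then $\Sigma\le4\ell(61)$. If $n=6$, then $\Sigma=0$ for $p=3$ and
$\Sigma\le\ell(32)+4\ell(163)$ otherwise. If $n\ge7$, then
$N_j>3^{2n/3}/2$ for $j\ne n/2$, and $N_{n/2}\ge41$. Thus
$\Sigma\le6\ell(85)$ for $n=7$ and $\Sigma\le7\ell(175)+\ell(41)$ for
$n\ge8$. This proves the claim.

Let $P_i$ be the spectral projections of $g$ and put
$\beta_i=\prod_{j\ne i}(\lambda_i-\lambda_j)$. For $h\in\Gamma$, set
$\alpha=\operatorname{tr}(P_ihP_jh^{-1})$. Every conjugate of $\alpha$ lies
in $[0,1]$, and $\beta_i\beta_j\alpha$ is an algebraic integer by Lagrange
interpolation. The conjugates of the algebraic integer
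$(\beta_i\beta_j)^2\alpha(1-\alpha)$ have geometric mean at most
$\exp(4\Sigma)/4<1$ in absolute value, so $\alpha\in\{0,1\}$. Hence $h$
permutes the eigenlines of $g$, and $g^h$ commutes with $g$. Therefore $h$
normalizes $\F_p[g]=\F_q$.

If $q=27$, then $|\Gamma|$ divides $2^5\cdot13$ and the Sylow $13$-subgroup
is normal. If $q=81$, then the image of $\Gamma\cap\SL_4(3)$ in $\PSL_4(3)$
has an element of order $20$, and so lies in $(4\times\Alt(6)){:}2$ by
\cite{atlas}. As it is a $3'$-group, its Sylow $5$-subgroup is normal. In
both cases $\Gamma$ again normalizes $\F_q$.
\end{proof}

The construction in part (ii) of the next lemma is that of Henrio
\cite{Henrio}.

\begin{lemma}\label{poly}
\begin{enumerate}[$(i)$]
\item Suppose that $c\in\F[x]$ has $s$ distinct roots and that $dx/c$ is
exact. Then no root is simple. If $s\ge2$, then $\deg c\ge p+s$, and if
also $\deg c\le2p$, then every multiplicity is at most $p$.
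\item Let $2\le k\le p$, $j=\lceil p/(k-1)\rceil$ and $d=jk-p$. Then
$2\le j\le d\le p$, with $j=d$ only if $k=2$. There are $a,b\in\F[x]$ of
degrees $j$ and $d-j$, with $a$ monic, such that $ab'-(k-1)a'b=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A simple root gives a residue. Partial fractions give a primitive
$\phi$ of $1/c$ which vanishes at $\infty$ and has degree at most
$\deg c-s$. If $s\ge2$, then
$\ord_\infty\phi'=\deg c>\ord_\infty\phi+1$, so $p$ divides
$\ord_\infty\phi$ and $p\le\deg c-s$. If a root $x_0$ has multiplicity
greater than $p$, we may apply this to $c/(x-x_0)^p$ to get $\deg c>2p$.

(ii) Put $i=d-j=(k-1)j-p$, so that $0\le i\le k-2$. Then $i=0$ only if
$k=2$, and $d\le(k-1)+(p-1)/(k-1)\le p$. Let $\rho_1,\dots,\rho_d$ consist
of $i$ copies of $1$ and $j$ copies of $1-k$. Their sum is $-p$, and no
proper non-empty subfamily has sum divisible by $p$. The $d-2$ homogeneous
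equations $\sum\rho_lx_l^u=0$, $1\le u\le d-2$, have a non-zero solution
with $x_1=0$. If two of the $x_l$ were equal, then by Vandermonde's
determinant the $\rho_l$ belonging to each value would sum to zero in $\F$.
So the $x_l$ are distinct. Now $\sum\rho_l/(x-x_l)$ vanishes to order $d$
at $\infty$, and is therefore a non-zero multiple of $\prod(x-x_l)^{-1}$.
Let $a$ have the roots with $\rho_l=1-k$, let $b$ have the others, and
scale $b$.
\end{proof}

For the rest of this section $G$ is any finite group with abelian Sylow
$p$-subgroups. A \emph{cover} is a $G$-torsor on the affine line over $\F$
or $K$. Its \emph{group} is the stabilizer of a connected component, and
its \emph{slope} is the largest upper ramification jump at $\infty$. For a
connected cover $T$ with group $L$, put $\epsilon(T)=(2\gen(T)-2)/|L|$.

\begin{thm}[Raynaud \cite{Ray1}]\label{raynaud}
Every finite group generated by its $p$-elements is the Galois group of a
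connected \'etale cover of the affine line over $\F$.
\end{thm}

\begin{lemma}\label{RH}
Let $T$ be a non-trivial connected cover with group $L$, inertia group $I$
and wild inertia group $Q$.
\begin{enumerate}[$(i)$]
\item The slope is at least $1$. If it is $1$, then $L=Q$ and all
non-trivial characters of $Q$ have slope $1$.
\item If $L\ne Q$, then $T$ has positive genus.
\item If $|Q|=q$ and all non-trivial characters of $Q$ have slope
$1+u/(q-1)$, then $\epsilon(T)=(u-1)/q-1/|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_\chi$ be the slope of the character $\chi$ of $Q$. The
Riemann--Hurwitz formula reads
$\epsilon(T)=-1-|I|^{-1}+|Q|^{-1}\sum_{\chi\ne1}\sigma_\chi$, which gives
(iii). If the slope is at most $1$, then
$-2/|L|\le-|I|^{-1}-|Q|^{-1}$. So $L=Q$ and equality holds, which gives
(i). By Dickson's list, a finite subgroup of $\PGL_2$ with only one
non-regular orbit on the projective line is a $p$-group. This is (ii).
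\end{proof}

Fix compatible primitive roots of unity in $\F$. If $g$ has order $N$ prime
to $p$, then \emph{monodromy $g$} refers to the Kummer torsor $x^{1/N}$ on
which $g$ acts by the chosen root of unity. Near $\infty$, a cover is
induced from a torsor under some $P\langle g\rangle$, where $P$ is a
$g$-invariant $p$-subgroup and the quotient by $P$ has monodromy $g$. We
call this torsor the \emph{datum}, and we allow $P$ to be larger than the
wild inertia group.

Write $P\otimes W(\F)$ as a direct sum of cyclic modules generated by
eigenvectors $e$ of $g$. By Artin--Schreier--Witt theory, a datum is
uniquely a finite sum of \emph{monomials} $p^i[cx^\nu]e$, one for each
\emph{shape} $(i,\nu,e)$. Here $e$ has order $p^s$, $0\le i<s$, the
exponent $\nu>0$ is prime to $p$, and $g$ acts on $x^\nu$ as it does on
$e$. The slope of this shape is $p^{s-1-i}\nu$, and the slope of the datum
is the largest one which occurs. A translation of $x$ alters a monomial
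only by monomials of smaller slope. Modulo such monomials, the coefficients
$c$ are additive.

We work on the Berkovich line over $K$, whose points are the closed discs
$D(a,r)$. At a disc $\xi$ with $r>0$ there is an \emph{upward} branch,
leading to $\infty$, and a \emph{downward} branch for each point of the
residual affine line. Let $\eta$ be a point of a torsor above $\xi$. Its
inertia group is an abelian $p$-group, and each character $\chi$ of this
group has a Swan conductor $\delta_\chi\ge0$. The \emph{depth} is
$\delta(\xi)=\max\delta_\chi$. We call $\xi$ \emph{wild} if
$\delta(\xi)>0$, that is, if the inertia group is non-trivial. The
characters with $\delta_\chi<\delta(\xi)$ then form a subgroup, whose
annihilator $Z_\eta$ we call the \emph{top group}.

\begin{lemma}\label{kato}
\begin{enumerate}[$(i)$]
\item The depth is continuous and piecewise affine in $\log r$. If
$\delta(\xi)=0$, its rate of growth along a branch at $\xi$ is the slope of
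the residual torsor at the corresponding point.
\item If $\xi$ is wild, the refined Swan conductors $v_\chi\,dx$ give an
isomorphism, equivariant for the stabilizer of $\eta$, from the character
group of $Z_\eta$ onto an $\F_p$-space $V$ of separable algebraic functions
of the residual coordinate $x$. The derivative of $\delta_\chi$ with
respect to $\log r$ is $1+\deg v_\chi$ on the upward branch and
$1+\ord_{\bar x}v_\chi$ on the downward branch at $\bar x$. If the inertia
group is elementary abelian, the forms $v_\chi\,dx$ are exact.
\item A $P\langle g\rangle$-torsor with Kummer quotient on $|x|=r$, or on
$|x|\ge r$, is a finite sum of monomials in which negative $\nu$ are
allowed. Its depth at $D(0,r)$ is the maximum of $0$ and the numbers
$p^{s-1-i}\log(|c|r^\nu)$. In the second case, the monomials with $\nu>0$
form the datum.
\end{enumerate}
\end{lemma}

\begin{proof}
This is Kato's theory \cite{Kato}, applied to the inertia group; see
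\cite[Section~3]{Dang} for its form on discs in equal characteristic. For
$y^p-y=f$ with $|f|>1$ and with the reduction $\bar f$ not a $p$th power,
the conductors are $\log|f|$ and $d\bar f$. Orders and degrees are
normalized on $\F(x)$.
\end{proof}

\begin{lemma}\label{facts}
\begin{enumerate}[$(i)$]
\item Torsors on finitely many discs and on the complement of slightly
smaller discs, meromorphic at their branch points, may be glued along
isomorphisms over the overlapping annuli. The result is algebraic.
\item A torsor over $K$ which is tame at its finite branch points is
defined over any algebraically closed subfield over which these points and
its datum are defined. A cover over $K$ specializes to one over $\F$ with
the same group, inertia group and slope.
\item A torsor on a closed disc $\xi$ with $\delta(\xi)=0$ is the base
change of its reduction, which is a cover over $\F$. The base change of a
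cover over $\F$ is induced by its datum on $|x|>1$.
\item For a $p'$-group, torsors on the complement of finitely many disjoint
closed discs correspond to torsors on the complement of their centres. They
are classified by a free pro-$p'$ group on inertia generators at the
centres.
\end{enumerate}
\end{lemma}

\begin{proof}
These are standard; see \cite{Ray1} and \cite[X, XIII]{SGA}. Part (i) is
rigid GAGA, (iii) is purity of the branch locus, and (iv) is the theory of
the tame fundamental group. For (ii), pull back along a Galois cover which
is defined over the subfield and absorbs the ramification. Then use the
invariance of the fundamental group of a proper curve under extension of
algebraically closed fields. Specialization follows by spreading out.
\end{proof}

\section{The Covers}

The \emph{mass} of a branch on which $\delta$ is positive is
$d\delta/d\log r-1$. A \emph{tail} is a maximal disc which contains no
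branch point and has depth zero. The group and slope of a tail are those of
its reduction. Its mass is that of its upward branch, which is its slope
minus $1$.

\begin{lemma}\label{mass}
\begin{enumerate}[$(i)$]
\item At a wild point, the downward masses sum to at most the upward mass.
If equality holds, the top group is the same on all adjacent branches.
\item In a disc without branch points all masses are non-negative. Hence,
along a path whose side discs contain no branch points, $\delta$ is a
convex function of $\log r$ wherever it is positive.
\item Consider a torsor on the complement $U$ of finitely many disjoint
closed discs. Suppose that $\delta>0$ on the paths in $U$ from these discs
to $\infty$, and that the mass at $\infty$ is the sum of the masses just
above the discs. Then the torsor reduces to $N_G(Z)$, where $Z$ is a top
group at $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
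(i) The downward mass at $\bar x$ is $\min\ord_{\bar x}v$ and the upward
mass is $\max\deg v$, for $0\ne v\in V$. The orders of the rational
function $\prod_{v\ne0}v$ sum to its degree, which gives the inequality.
Equality means that at each point all non-zero $v$ have the same order. So
all characters of maximal depth remain of maximal depth on each branch.

(ii) By (i), a path of negative mass can be continued downwards through any
wild point. By spherical completeness, and because $\delta$ vanishes near
classical points, a maximal such path ends at a tail. This contradicts
Lemma~\ref{RH}(i). Convexity now follows from (i).

(iii) By (i) and (ii), equality holds in (i) at every wild point of $U$,
and every tail in $U$ has slope $1$. By Lemma~\ref{RH}(i), the group of
such a tail is the top group just above it. Thus $\eta\mapsto Z_\eta$
extends to an equivariant map which is constant on the components of the
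torsor.
\end{proof}

\begin{lemma}\label{gm}
If $p$ divides $|G|$ and $g\in G$ is a $p'$-element, then there is a
$G$-torsor on $\mathbb A^1_\F\setminus\{0\}$ with monodromy $g$ at $0$ and
with slope in $(0,1]$ at $\infty$.
\end{lemma}

\begin{proof}
Let $g$ have order $N$ and take distinct $x_1,\dots,x_N\in\F$. The
$\langle g\rangle$-torsor $z^N=\prod(x-x_l)$ is trivial on $|x|>1$. For
$0<|\tau|<1$, the torsor $y^p-y=\tau x$ is trivial on $|x|<|\tau|^{-1}$.
Induce both to $G$ and glue. The result is defined over
$\overline{\F(\tau)}$, and we embed this field in $K$ afresh so that
$|\tau|>1$.

For large $r$ we have $\delta(D(0,r))=\log(|\tau|r)$. By convexity,
$D(0,1)$ is wild and has upward mass at most $0$. By Lemma~\ref{mass}, the
branch towards some $x_l$ has mass at most $0$, and this persists down to
the first disc about $x_l$ of depth zero. The reduction at that disc has
slope in $(0,1]$. Applying Lemma~\ref{facts}(iii) after adjoining
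$(x-x_l)^{1/N}$ shows that it has monodromy $g$ at $0$ and no other finite
branch point.
\end{proof}

Now assume that $G$ has a strongly $p$-embedded subgroup $H$, with
$S\in\syl_p(H)$ abelian of rank $n\ge1$. Let $\Omega$ be the set of cosets
of $H$. Call a cover or a tail \emph{essential} if its group fixes no point
of $\Omega$. As $O^{p'}(G)$ is transitive on $\Omega$, essential covers
exist by Theorem~\ref{raynaud}. Slopes lie in $|G|^{-1}\mathbb Z$, so there
is a least slope $\sigma$ of an essential cover. By Lemma~\ref{RH}(i),
$\sigma>1$.

\begin{lemma}\label{label}
A cover over $K$ has finitely many essential tails. Over their complement
it has a locally constant equivariant map to $\Omega$, which we call the
label. In particular, an essential cover has an essential tail.
\end{lemma}

\begin{proof}
Each essential tail has mass at least $\sigma-1$, so finiteness follows
from Lemma~\ref{mass}. Label a wild point by the fixed point of its inertia
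group. The stabilizer of the wild point also fixes this label. The group of
a component over an inessential tail has order divisible by $p$ and so
fixes exactly one point of $\Omega$, which we take as the label of the
component. Points near $\eta$ have stabilizers contained in that of $\eta$,
so the label is locally constant.
\end{proof}

\begin{lemma}\label{rigid}
If an essential cover of slope $\sigma$ has its datum in
$P\langle g\rangle$, then at most one shape for $P\langle g\rangle$ has
slope less than $\sigma$.
\end{lemma}

\begin{proof}
We may suppose that the cover and its datum $f$ are defined over $\F$.
Assume that $\mathfrak m_1$ and $\mathfrak m_2$ are two shapes of slope
less than $\sigma$, the slope of $\mathfrak m_1$ being at most that of
$\mathfrak m_2$. Form $f_i$ by adding $\tau$ to the coefficient of
$\mathfrak m_i$ in $f$. If $0<|\tau|<1$, then $f$ and $f_i$ define the same
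torsor on a thin annulus outside $D(0,1)$, and gluing gives an essential
cover with datum $f_i$. It is defined over $\overline{\F(\tau)}$, so such a
cover also exists with $|\tau|>1$. We claim that, for some $x_0\in K$, all
coefficients of $f_i(x+x_0)$ are integral.

For large $r$ we have $\delta(D(0,r))=\sigma\log r$. Also each character
$\chi$ of $P$ has depth $0$ or $\sigma_\chi\log r+c_\chi$ with
$c_\chi\ge0$, since non-zero polynomials in $\tau$ over $\F$ have absolute
value at least $1$. Let $D(x_0,r_0)$ be an essential tail. Its slope is at
least $\sigma$, so convexity gives $r_0=1$ and
$\delta(D(x_0,r))=\sigma\log r$ for all $r\ge1$. By Lemma~\ref{mass}(iii),
the torsor on $U=\{|x-x_0|>1\}$ reduces to $N_G(Z)$, with $Z$ the top
group.

The depth $\bar\delta$ of the quotient $N_G(Z)/Z$-torsor is at most
$\delta$, and so tends to $0$ as $r\to1$. If
$\bar\delta=\bar\sigma\log r+\bar c$ for large $r$, with $\bar\sigma>0$ and
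$\bar c\ge0$, then convexity forces $\bar\delta=\bar\sigma\log r$
throughout, and we may apply Lemma~\ref{mass}(iii) again. Eventually we
reach a quotient whose depth vanishes for large $r$, and hence on all of
$U$. This quotient is split on the side discs and has tame reductions along
the path, so it is a Kummer torsor. Thus the cover reduces on $U$ to its
inertia group at $\infty$. Letting $r\to1$ in Lemma~\ref{kato}(iii) proves
the claim.

The coefficient of $\mathfrak m_2$ in $f(x+x_0)$ is $\varphi(x_0)$, where a
$p$-power of $\varphi$ is a polynomial over $\F$. In $f_1(x+x_0)$ this
coefficient is still $\varphi(x_0)$, and in $f_2(x+x_0)$ it is
$\varphi(x_0)+\tau$. Since $f_1$ is not integral, the point $x_0$ for $f_1$
has $|x_0|>1$. As $\varphi(x_0)$ is integral, $\varphi$ is constant. But
then no translate of $f_2$ is integral, a contradiction.
\end{proof}

\begin{lemma}\label{standard}
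\begin{enumerate}[$(i)$]
\item If $|S|=p$ and $N_G(S)=C_G(S)$, then some essential cover has its
datum in a group $S\times\langle g\rangle$, with $S$-part $y^p-y=x^2$.
\item Suppose that $n\ge2$ and put $q=p^n$. Then $\sigma=1+k/(q-1)$ with
$2\le k\le p$, and $S$ may be identified with $\F_q$ so that the datum of
some essential cover induces the $\F_q\rtimes\F_q^*$-torsor
\begin{equation}\label{std}
z^{q-1}=x^k,\qquad y^q-y=xz.
\end{equation}
In particular, $N_G(S)/C_G(S)$ contains a subgroup of index less than $p$
in $\F_q^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), Lemma~\ref{rigid} gives $\sigma=2$, and we complete the square.

For (ii), choose an essential cover $T$ over $\F$ of slope $\sigma$, with
datum $f$ in $P\langle g\rangle$, such that $|P|$ is maximal. We may assume
that $P\le S$. Consider an irreducible summand of $\Omega_1(P)$, of order
$p^m$. On it $g$ has the same eigenvalues as on the $x^{up^i/(p^m-1)}$, for
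some $0<u<p^m$. This summand contributes one shape of slope at most $1$ for
each non-zero digit of $u$ in base $p$. By Lemma~\ref{rigid},
$\Omega_1(P)$ is irreducible and we may take $u<p$. Put $\nu=u/(p^m-1)$. If
$m\ge2$, then $P$ is elementary abelian, since otherwise there is a second
shape, of slope $p\nu<1$.

Suppose that $P<S$ and put $C=C_G(P)$. We first construct a
$C\langle g\rangle$-torsor $X$ on $\mathbb A^1_\F\setminus\{0\}$ with
monodromy $g$ at $0$, with slope at most $1$, and with wild inertia group
$Q\not\le P$.

Assume that $m<n$. By transfer, $P$ embeds in $C/O^p(C)$. Let $C_0\le C$ be
the preimage of a $g$-invariant complement to $\Omega_1(P)$ in
$\Omega_1(C/O^p(C))$. Then $C_0\cap P=1$ and $p$ divides $|C_0|$, so
Lemma~\ref{gm} for $C_0\langle g\rangle$ provides $X$.

Assume that $m=n$. Then $P=\Omega_1(S)$, so $C$ has a normal $p$-complement
$O$, and $C/O$ is homocyclic. Let $C_2/O=\Omega_2(C/O)$ and apply
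Lemma~\ref{gm} to $C_2\langle g\rangle/P$. Modulo $O$, the resulting torsor
is a single monomial with exponent $\nu$. This lifts to a monomial for
$C_2/O$ of slope $p\nu<1$. The fibre product of the two torsors over their
common quotient is the required $X$.

Take $0<|\tau|<1$ and twist $X(\tau x)$ by the class $f$. This is possible
because $P$ is abelian and normal in $C\langle g\rangle$, and the quotient
of $X$ by $C$ is a Kummer torsor. On $1<|x|<|\tau|^{-1}$ the twist is
induced from $f$, so it can be glued to $T$. We obtain an essential cover
of slope $\sigma$ with datum in some $PQ\langle g'\rangle$, contrary to the
choice of $P$.

Hence $P=S$ is elementary abelian. By Lemma~\ref{rigid}, $\sigma$ is the
least exponent greater than $1$ of a shape. This is $1+u/(q-1)$ if $u>1$,
and $1+p/(q-1)$ if $u=1$. A translation removes the monomial with exponent
$\nu$, and a scaling gives \eqref{std}.
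\end{proof}

\section{Proof of Theorem A}

We now assume the hypothesis of Theorem~A and keep the notation of
Lemma~\ref{standard}(ii). Write $N_G(S)=SR$ with $R$ a $p'$-group, let
$\Gamma=N_G(S)/C_G(S)$, and let $\alpha\in\Omega$ be the point fixed by
$S$. By Lemma~\ref{singer}, $\Gamma\le\GammaL_1(q)$.

A connected cover over $\F$ is \emph{standard} if it has an inertia group
$S\langle g\rangle$ with $g\in R$ and its datum induces \eqref{std}. The
groups of standard covers are permuted by $N_G(S)$, because a semilinear
change in \eqref{std} is undone by applying a power of Frobenius to the
coefficients and scaling $x$. We fix an essential standard cover $T$ with
group $L$.

Take $j,d,a,b$ from Lemma~\ref{poly}(ii), and put $w=jk=p+d$ and
$M=w/(q-1)$. For $t\in K^*$, let $E_t$ be the torsor
\[z^{q-1}=a^k,\qquad y^q-y=tabz=ta^\sigma b.\]
As $\sigma\equiv1-k\pmod p$, the derivative of $a^\sigma b$ is
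$a^{\sigma-1}$, which has degree $M$. So the datum of $E_t$ is
\begin{equation}\label{datum}
z^{q-1}=x^w,\qquad y^q-y=tx^M(c_dx^d+c_1x+c_0),\qquad c_d,c_1\in\F^*.
\end{equation}
The first term is the $p$th power of a monomial whose exponent $(M+d)/p$ is
prime to $p$. The slope is therefore $1+M$, and translations alter only
$c_0$. We call an essential cover over $K$ \emph{special} if its datum lies
in $N_G(S)$ and induces that of some $E_t$.

For $2\le u\le2p$, say that a branch consisting of discs about $x_0$ has
\emph{type $u$} if it has mass $u/(q-1)$ and the torsor on it is induced
from an $N_G(S)$-torsor whose $\Gamma$-quotient induces
$z^{q-1}=(x-x_0)^u$. The monodromy of this quotient has order at least
$(q-1)/2p$, and so is irreducible on $S$.

\begin{lemma}\label{vertex}
If the upward branch at a wild point $\xi$ has type $u$, then one of the
following holds.
\begin{enumerate}[$(i)$]
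\item The $\Gamma$-quotient at $\xi$ induces $z^{q-1}=\bar c$, where
$\bar c\in\F[x]$ has degree $u$ and $dx/\bar c$ is exact. The branch at a
root of multiplicity $u'$ has type $u'$, and the other downward branches
have mass $0$.
\item $u=2p$ and the downward masses sum to at most $2/(q-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By irreducibility, the inertia group and the top group at $\xi$ are both
$S$. So $|V|=q$, and the Galois group of $\F(x)(V)$ acts on $V$ as a
subgroup $\Gamma_0$ of $\Gamma$. By Lemma~\ref{mass}(ii), the elements of
$V$ have no finite poles. Thus $\Pi=\prod_{v\ne0}v$ is a polynomial of
degree at most $2p$.

Suppose that $\Gamma_0\not\le\F_q^*$. The cyclic tame extension with group
$\Gamma_0/(\Gamma_0\cap\F_q^*)$ is unramified at $\infty$, so it ramifies
at two or more finite points. Let $\gamma$ generate the inertia group in
$\Gamma_0$ at one of them, and let $s>1$ be the order of its field
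automorphism. Then $\gamma^s\in\F_{p^{n/s}}^*$, and every element of
$(\gamma-1)V$ vanishes at the point to order at least $1/|\gamma|$. If
$\gamma^s\ne1$, this subspace is $V$ and $|\gamma|\le s(p^{n/s}-1)$. If
$\gamma^s=1$, it has dimension at least $n-n/s$. In either case $\Pi$
vanishes to order at least $(p^{n-n/s}-1)/s$. This exceeds $p$, because
$n\ge3$ and $p\nmid s$. Two such points are impossible, so
$\Gamma_0\le\F_q^*$.

We may now write the elements of $V$ as $\sum_i\lambda^{p^i}v_i$, with
$\lambda\in\F_q$ and $0\le i<n$, where $\gamma\in\Gamma_0$ multiplies $v_i$
by $\gamma^{p^i}$. If $v_i\ne0$, then $\bar c_i=v_i^{q-1}$ is a polynomial
whose degree is at most $u$ and is congruent to $p^iu$ modulo $q-1$. Also
$dx/\bar c_i=v_i^{-q}v_i\,dx$ is exact. Since $u\le2p$ and $n\ge3$, the
condition on the degree gives $i=0$, or $i=n-1$ and $\deg\bar c_i=u/p$. If
$v_{n-1}\ne0$, then $u/p=2$ by Lemma~\ref{poly}(i), and the downward masses
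sum to at most $\deg v_{n-1}$, which is (ii). Otherwise (i) holds with
$\bar c=\bar c_0$.
\end{proof}

For an essential cover, let $\mathcal G$ be the Green function of the union
of the essential tails. It vanishes on these tails, is harmonic elsewhere,
and equals $\log r-\kappa$ on large discs of radius $r$. For a single tail
of radius $r_0$ we have $\kappa=\log r_0$. For tails of radii $r_l$ lying
in distinct branches below a disc of radius $\rho$, we have
\begin{equation}\label{star}
\frac1{\log\rho-\kappa}=\sum_l\frac1{\log(\rho/r_l)}.
\end{equation}
The next lemma is the main calculation.

\begin{lemma}\label{capacity}
A special cover satisfies $\kappa\le-\log|t|/(M+d)$. If equality holds, the
number of essential tails is $1$ or $d$.
\end{lemma}

\begin{proof}
Translate so that $D(0,r_0)$ is an essential tail. Let $\rho\ge r_0$ be
least such that the path above $\xi=D(0,\rho)$ has mass $M$. By
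Lemmas~\ref{mass}(iii) and \ref{facts}(iv), the torsor on $|x|>\rho$
reduces to its inertia group at $\infty$. So the upward branch at $\xi$ has
type $w$, and Lemma~\ref{kato}(iii) and \eqref{datum} give
\begin{equation}\label{weak}
p\,\delta(\xi)\ge\log|t|+(M+d)\log\rho.
\end{equation}

If $\delta(\xi)=0$, then $\xi$ is a tail carrying all the mass. It is the
only essential tail, and \eqref{weak} is the assertion. Suppose that
Lemma~\ref{vertex}(ii) holds at $\xi$. Essential tails have mass at least
$2/(q-1)$, so there is only one, and between it and $\xi$ the derivative of
$\delta$ is $1+2/(q-1)=(M+d)/p$. Thus
$p\,\delta(\xi)=(M+d)\log(\rho/r_0)$, and again \eqref{weak} is the
assertion.

So assume that Lemma~\ref{vertex}(i) holds. By the choice of $\rho$, the
polynomial $\bar c$ has $s\ge2$ distinct roots. By Lemma~\ref{poly}(i),
$s\le d$ and the multiplicities satisfy $2\le w_l\le p$. At a wild point
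whose upward branch has type $w_l$, Lemmas~\ref{vertex} and \ref{poly}(i)
show that one downward branch has type $w_l$ and the rest have mass $0$. So
the $l$th branch continues with constant mass to a tail $D(x_l,r_l)$, and
\begin{equation}\label{leg}
\delta(\xi)=\Big(1+\frac{w_l}{q-1}\Big)\log(\rho/r_l).
\end{equation}
All essential tails are among these $s$ tails. By \eqref{star},
$\log\rho-\kappa\ge\delta(\xi)/(M+d)$, with equality only if there are $d$
essential tails. It therefore suffices to improve \eqref{weak} to
\begin{equation}\label{strong}
\delta(\xi)\ge\log|t|+(M+d)\log\rho.
\end{equation}

By Lemma~\ref{mass}(iii), the torsor reduces to $N_G(S)$ outside the $s$
tails. Choose $r_l<r_l'<\rho$ so that the depth at $D(x_l,r_l')$ is less
than $\delta(\xi)/2q$. On the set where $|x-x_l|\ge r_l'$ for all $l$, the
induced $\F_q\rtimes\F_q^*$-torsor has equations
\[z^{q-1}=c=\prod(x-x_l)^{w_l},\qquad y^q-y=zh,\]
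where $h$ is analytic, and meromorphic at $\infty$. We may change $h$ by
$c\psi^q-\psi$ for any such function $\psi$, and we use this freedom twice.

First, at $\infty$ some Laurent series $\psi$ converts $zh$ into
\eqref{datum}, up to a factor in $\F_q^*$. We use its polynomial part.
Since $w<q$, the rest of $\psi$ contributes only $O(1/x)$ to $h$. So $h$
now has degree $d$, and its leading coefficient has absolute value $|t|$.

Secondly, on the circle $|x-x_l|=r_l'$, repeatedly replace the terms of
$zh$ which have norm greater than $1$ and are $q$th powers by their $q$th
roots. The terms of norm greater than $1$ which remain are $p^i$th powers,
with $i<n$, of monomials of distinct shapes. By Lemma~\ref{kato}(iii), we
obtain a function $\psi_l$ on the circle with
\begin{equation}\label{small}
\log|z(h-c\psi_l^q+\psi_l)|<\delta(\xi)/2.
\end{equation}
After changing $h$ by the sum of the polar parts of the $\psi_l$, we may
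assume that each $\psi_l$ is a power series in $x-x_l$. This does not
affect the leading term of $h$.

Put $\phi=h/c$, so that $zh=z^q\phi$ and $\phi$ vanishes at $\infty$. Let
$\bar\phi$ be its reduction at $\xi$, after scaling to norm $1$. If
$\bar\phi$ is not a $p$th power, then $\delta(\xi)=\log|zh|_\xi$, and
\eqref{strong} follows from Cauchy's inequality for $h$.

If $\bar\phi$ is a $p$th power, it has a pole of order at least $p$ in the
direction of some $x_l$. Then, for $r_l'\le r<\rho$, the dominant terms of
$\phi$ on $|x-x_l|=r$ have exponent at most $-p$. Hence the derivative of
$\log|zh|$ with respect to $\log r$ is at most $qw_l/(q-1)-p<1/2$. Since
$\log|zh|_\xi\ge\delta(\xi)$, equation \eqref{leg} gives
$\log|zh|\ge\delta(\xi)/2$ on $|x-x_l|=r_l'$. By \eqref{small},
$|z\psi_l|>1$ and $|\phi-\psi_l^q|<|\phi|$ there. So the dominant terms of
$\phi$ have non-negative exponents. This contradiction proves
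\eqref{strong}.
\end{proof}

\begin{lemma}\label{hodge}
Let $Y$ be a component of a special cover with $|t|\ne1$. Let $L^*$ be its
group and $\Delta^*$ the $L^*$-orbit formed by its labels at $\infty$.
\begin{enumerate}[$(i)$]
\item Equality holds in Lemma~\ref{capacity}.
\item There is a connected cover $Y_0$ over $\F$ with group $L^*/L_0$,
where $L_0$ acts trivially on $\Delta^*$, and an equivariant map
$Y\to Y_0$ over a polynomial $\psi\in K[x]$ with
$\log^+|\psi|=(\deg\psi)\mathcal G$.
\item Let $T_1$ be a component of the reduction of $Y$ at an essential
tail, with group $L_1$, wild inertia group $S$ and slope $1+2/(q-1)$. Then
the reduction of $\psi$ at this tail is purely inseparable, and
$L^*=L_1L_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{facts}(ii), $Y$ is defined over a finite extension $F$ of
$\F(t)$. Let $\mathcal C$ be the smooth projective curve with function
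field $F$. Each place $v$ of $F$ gives an embedding in $K$, and hence a
special cover with invariants $\mathcal G_v$ and $\kappa_v$. For almost all
$v$ the only essential tail is $D(0,1)$. By Lemma~\ref{capacity} and the
product formula,
\begin{equation}\label{sum}
\sum_v\kappa_v\le-\sum_v\frac{\log|t|_v}{M+d}=0.
\end{equation}

After enlarging $F$, choose an equivariant projective semistable model
$\mathcal Y\to\mathcal C$ of the completion of $Y$, marked at the points at
infinity, such that $\mathcal X=\mathcal Y/L^*$ dominates
$\mathbb P^1\times\mathcal C$. Essential tails have positive genus by
Lemma~\ref{RH}(ii), so they occur among the components of the fibres of
$\mathcal X$. Let $\Sigma$ be the section $x=\infty$. Let $D$ be the
effective $\mathbb Q$-divisor on $\mathcal X$ with horizontal part $\Sigma$
whose coefficient on a component above $v$ is the value there of
$\mathcal G_v$.

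Harmonicity says that $D$ has intersection number zero with each vertical
component of its support. The pull-back of $\{\infty\}\times\mathcal C$ is
obtained in the same way from $\log^+|x|_v$, and has intersection number
zero with $\Sigma$. Near $\Sigma$ the two functions differ by $-\kappa_v$.
Hence
\[D^2=D\cdot\Sigma=-\sum_v\kappa_v\ge0.\]

The support of $D$ is connected and lies over the complement of the
essential tails. By Lemma~\ref{label}, each component of its preimage in
$\mathcal Y$ has a label, and components which meet have the same label. So
the pull-back of $D$ is $\sum_{\beta\in\Delta^*}D_\beta$, where the
$D_\beta$ are disjoint and are permuted transitively by $L^*$. Also
$|\Delta^*|>1$, as $Y$ is essential. For $\beta\ne\gamma$, the divisor
$D_\beta-D_\gamma$ is orthogonal to an invariant ample class, and its
square is a positive multiple of $D^2$. By the Hodge index theorem, $D^2=0$
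and $D_\beta-D_\gamma$ is numerically trivial. In particular, equality
holds in every term of \eqref{sum}. The given embedding of $F$ in $K$
defines a place, so (i) holds.

Over $\F$, a numerically trivial divisor is torsion. So suitable multiples
of the $D_\beta$ are linearly equivalent, and they move in a pencil without
base points. Let $\mathcal Y\to Y_0$ be its Stein factorization. Each
$D_\beta$ is supported on a union of fibres. The class of a fibre is
invariant, so $L^*$ acts on $Y_0$, and the kernel $L_0$ fixes every
$D_\beta$. The quotient $Y_0/L^*$ is rational. By Zariski's lemma, $D$ is a
multiple of a fibre of $\mathcal X\to Y_0/L^*$. Choose a coordinate $\psi$
with its pole at this fibre. Then $\psi\in F[x]$ and
$\log^+|\psi|_v=(\deg\psi)\mathcal G_v$.

We may suppose $F$ chosen so that $\deg\psi$ is minimal. If $Y_0$ had
ramification index $e>1$ over a finite point $\lambda$, then, as $Y$ is
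\'etale over the affine line, $\psi-\lambda$ would be the $e$th power of a
polynomial over an extension of $F$. That polynomial is algebraic over
$\F(\psi)$, so the Stein factorization over the extension would give a
smaller degree. This proves (ii).

In (iii), reduction gives an equivariant map $T_1\to Y_0$ over a
non-constant polynomial $\bar\psi$. As $L_0$ is a $p'$-group, an inertia
group $I_0$ of $Y_0$ has $S$ as its Sylow $p$-subgroup and acts irreducibly
on it. So all non-trivial characters of $S$ have the same slope
$1+u/(q-1)$ for $Y_0$, with $u$ an integer. This slope exceeds $1$ and is
prime to $p$, whence $u\ge2$. By Lemma~\ref{RH}(iii),
\[\epsilon(T_1)<\frac1q\quad\text{and}\quad
\epsilon(Y_0)\ge\frac1q-\frac1{|I_0|}>\frac1{2q}.\]
By the Riemann--Hurwitz formula, the separable degree of $\bar\psi$ is at
most $\epsilon(T_1)/\epsilon(Y_0)<2$. Therefore $\bar\psi^*Y_0$ is
connected. As $T_1$ maps onto it, $L_1$ maps onto $L^*/L_0$.
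\end{proof}

We now construct special covers. Take disjoint closed discs which contain
all the roots of $a$. Suppose that on each slightly larger disc we have a
$G$-torsor whose restriction to the boundary annulus comes from an
$S\langle g_l\rangle$-torsor inducing $E_t$, with monodromy $g_l\in R$. By
Lemma~\ref{facts}(iv), there is a connected
$\langle g_1,g_2,\dots\rangle$-torsor with these monodromies outside the
discs. It induces the $\F_q^*$-torsor $z^{q-1}=a^k$, so the second equation
of $E_t$ extends it to a torsor under $S\langle g_1,g_2,\dots\rangle$. We
glue the given torsors to this one. The identification with
$z^{q-1}=a^k$ may be prescribed at one disc. At the others, the
Artin--Schreier equations then agree up to a factor in $\F_q^*$. These
other discs will always carry pull-backs of standard covers, for which the
factor is absorbed by scaling the coordinate. The group of the resulting
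cover contains the groups of the pieces.

Suppose that $|t|>1$. On the open unit disc about a root of $a$, choose
$\beta$ with $\beta^{q-1+k}=tb$. Then $\Phi=\beta^{q-1}a$ is a coordinate
on this disc, and $E_t$ is the pull-back of \eqref{std} by $\Phi$. So we
may glue in any $j$ standard covers, one on each of the discs $|\Phi|\le1$.

\begin{lemma}\label{two}
We have $k=2$.
\end{lemma}

\begin{proof}
Gluing in $j$ copies of $T$ gives a special cover with exactly $j\ge2$
essential tails. By Lemmas~\ref{hodge}(i) and \ref{capacity}, $j=d$. Now
use Lemma~\ref{poly}(ii).
\end{proof}

From here on we take $a=x^p-x$ and $b=1$, so that $\Phi$ is a constant
multiple of $a$. Let $\Delta$ be the orbit of $\alpha$ under $L$.

\begin{lemma}\label{identify}
$L^\Delta$ is $\PSL_2(q)$ in its action on the projective line.
\end{lemma}

\begin{proof}
The group $L^\Delta$ and its point stabilizer satisfy the hypothesis of
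Theorem~A, and the corresponding quotient of $T$ is an essential standard
cover for them. So we may suppose that $G=L$ is faithful on
$\Delta=\Omega$.

Let $P_\infty$ be the point at infinity of $T$ with stabilizer
$I=S\langle g\rangle$. Let $N$ be the order of $g$ and put $m=N\sigma$, an
integer prime to $p$. The local field at $P_\infty$ is given by $z_1^N=x$
and $y^q-y=z_1^m$. Multiplying $z_1$ by a primitive $m$th root of unity
defines an automorphism $\theta$ of order $m$ which commutes with $I$. It
acts on the punctured residue disc $T_\infty$ at $P_\infty$.

Take $|t|>1$ and let $U'$ be the pull-back of $T_\infty$ by $\Phi$. This is
a connected $I$-torsor on $|\Phi|>1$. Glue $p$ copies of $T$ to the induced
$L$-torsor, using the projection $U'\to T_\infty$, except that for the
second copy we compose the projection with $\theta$. We get a special cover
with group $L$. In Lemma~\ref{hodge} we have $L_0=1$, so the first two
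tails give purely inseparable equivariant maps $\pi_1,\pi_2:T\to Y_0$.
Since $\mathcal G=\frac1p\log^+|\Phi|$, both have degree
$e=(\deg\psi)/p$, which is thus a power of $p$.

The connected set $U'$ maps into the residue disc of a single point $P_0$
of $Y_0$. Let $\varpi$ and $\varpi_0$ be local parameters at $P_\infty$ and
$P_0$. On $U'$ we have $|\psi|=|\Phi|^e$, so $\varpi_0/\varpi^e$ has
absolute value $1$ everywhere. Its reductions have no zeros or poles, and
so are all equal to one constant $\gamma\in\F^*$. Therefore
\[\pi_1^*\varpi_0=\gamma\varpi^e+\cdots,\qquad
\pi_2^*\varpi_0=\gamma\zeta^e\varpi^e+\cdots,\]
where $\zeta$ is a primitive $m$th root of unity. It follows that
$\pi_2=\theta_0\pi_1$ for an automorphism $\theta_0$ of $Y_0$ which
commutes with $L$, fixes $P_0$ and acts with order $m$ on the tangent line
there. Passing to a power, we may assume that $\theta_0$ has order $m$. It
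fixes all $n_\infty=|L:I|$ points at infinity.

The curves $Y_0$ and $T$ have the same genus, so
$2\gen(Y_0)-2=n_\infty(N-1)$ by Lemma~\ref{RH}(iii). The Riemann--Hurwitz
formula for $Y_1=Y_0/\langle\theta_0\rangle$ gives
\[n_\infty(N-1)\ge m(2\gen(Y_1)-2)+n_\infty(m-1).\]
As $m-N=2m/(q+1)$, we conclude that $Y_1$ is rational and
$n_\infty\le q+1$. On the other hand, $n_\infty\ge|\Delta|\ge q+1$, since
$I$ fixes $\alpha$ and $S$ is semiregular on $\Delta\setminus\{\alpha\}$.
So $\Delta$ is the set of points at infinity of $Y_1$, and
$L\le\PGL_2(\F)$. Finally, $L$ is generated by $p$-elements, being the
group of a cover of the affine line, and it has a non-normal Sylow
$p$-subgroup of order $q\ge27$. Dickson's list gives the result.
\end{proof}

Let $J$ be the subgroup of those elements of $G$ which stabilize $\Delta$
and induce on it a permutation normalizing $L^\Delta$.

\begin{lemma}\label{last}
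We have $J=G$.
\end{lemma}

\begin{proof}
Let $T'$ be any standard cover, with group $L'$. Glue it to $p-1$ copies of
$T$, with $|t|>1$. By Lemmas~\ref{hodge}(i) and \ref{capacity}, all $p$
tails are essential. By Lemma~\ref{hodge}(iii), $LL_0=L'L_0$. So $\Delta$
is the orbit of $\alpha$ under $L'$, and $L'^\Delta=L^\Delta$. Hence $J$
contains the group of every standard cover. Since $N_G(S)$ fixes $\alpha$
and permutes these groups, $N_G(S)\le J$.

We claim that $N_G(E)\le J$ whenever $1\ne E\le S$. Let $E$ be a maximal
counterexample and put $C=C_G(E)$. By the Frattini argument, $C\not\le J$.
So $(C\cap J)/E$ is strongly $p$-embedded in $C/E$. Let $|S:E|=p^r$. The
group $C_\Gamma(E)$ is cyclic of some order $s$ dividing $n$, and
$n-r\le n/s$. Thus $s\le r+1$. If $r\ge2$, then Lemma~\ref{standard}(ii)
for $C/E$ gives $s\ge(p^r-1)/(p-1)$, which is impossible. So $r=1$, and
$s=1$ as $n\ge3$. Therefore $C$ has a normal $p$-complement. By
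Lemma~\ref{standard}(i), there is a $C/E$-cover $X$ whose group is not
contained in $(C\cap J)/E$ and whose $S/E$-quotient is $y^p-y=x^2$. Its
tame monodromy lifts to a $p'$-element of $C_G(S)$, and so of $R$.

Write $E=\{v\in\F_q:\operatorname{Tr}(\lambda v)=0\}$ and now take
$0<|t|<1$. The set $D_1=\{|\Phi|\le1\}$ is a single disc, on which we put
$\Phi^*T$. Its reduction is a Frobenius pull-back of $T$, with group $L$
and slope $\sigma$. Choose $x_0$ and $z_0$ with $\lambda tz_0=1$ and
$z_0^{q-1}=a_0^2$, where $a_0=a(x_0)$. Then $|a_0|>1$ and $x_0\notin D_1$.
Put $x=x_0+u$. On the sheet through $z_0$, the $S/E$-quotient of $E_t$ is
\[y^p-y=a_0\Big(1+\frac{u^p-u}{a_0}\Big)^{\sigma}
=a_0-(u^p-u)+\frac{(u^p-u)^2}{a_0}-\cdots,\]
because $\sigma\equiv-1\pmod p$. On a disc slightly larger than
$D_2=\{|u|^{2p}\le|a_0|\}$, every term other than the first two and
$u^{2p}/a_0$ has norm less than $1$. So there this torsor is
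$y^p-y=u_1^2$, where $u_1=u/a_0^{1/2p}$.

As $C$ is the fibre product of $C/E$ and $S$ over $S/E$, the torsors
$X(u_1)$ and $E_t$ combine to give a $C$-torsor near $D_2$. The discs $D_1$
and $D_2$ are disjoint, and gluing gives a special cover whose group $L^*$
contains $L$ and is not contained in $J$. But Lemma~\ref{hodge}(iii) for
the tail $D_1$ gives $L^*=LL_0\le J$. This proves the claim.

If $J\ne G$, then $J$ is strongly $p$-embedded in $G$.
Lemmas~\ref{standard} and \ref{two}, applied with $J$ in place of $H$, give
a cover with a datum of the form \eqref{std}, with $k=2$, whose group is
not contained in $J$. Its tame monodromy has order $(q-1)/2$ on $S$, and
elements of $\GammaL_1(q)\setminus\F_q^*$ have smaller order. So, after a
Frobenius twist and a scaling, this cover is standard for our
identification of $S$ with $\F_q$. This contradicts the first paragraph.
\end{proof}

By Lemma~\ref{last}, $\Delta=\Omega$, and so
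$\PSL_2(q)\le G^\Omega\le\PGammaL_2(q)$ by Lemma~\ref{identify}. The kernel
of the action is a $p'$-group, and is therefore $O_{p'}(G)$. Since
$H^\Omega$ normalizes $S^\Omega$, the Frattini argument gives
$H=O_{p'}(G)N_G(S)$. Theorem~A is proved.

\section{Proof of Theorem B}

Put $X=\PGL_3(q)$ and let $D\le A\cap B$ be the diagonal subgroup. Let
$L_1\le A$ and $L_2\le B$ be the Levi subgroups containing $D$, both
isomorphic to $\GL_2(q)$. Set $Z_i=Z(L_i)$ and $U_i=S\cap L_i$, and let
$s_i\in L_i$ be the permutation matrix of order two. Then $C_X(Z_i)=L_i$.

\begin{lemma}\label{levi}
We have $C_G(Z_1)=L_1$.
\end{lemma}

\begin{proof}
For $1\ne z\in Z(S)$ we have $C_G(z)=C_A(z)\le B$. Since $B$ is transitive
on the non-trivial elements of $O_p(B)=U_1Z(S)$, it follows that
$C_G(u)\le B$ for $1\ne u\in U_1$. Put $C=C_G(Z_1)$. A calculation in $B$
gives $C_C(u)=U_1\times Z_1$. Hence $U_1$ is a Sylow $p$-subgroup of $C$,
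and $N_C(U_1)$ is strongly $p$-embedded in $C$. By coprime action,
$O_{p'}(C)=Z_1$. Theorem~A now gives $C/Z_1\le\PGammaL_2(q)$, and this
group contains $L_1/Z_1\cong\PGL_2(q)$. A field automorphism would
centralize a non-trivial element of $U_1$, so $C=L_1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Conjugation by $s_2$ maps $U_1D$ onto $Z(S)D$, and conjugation by $s_1$
maps $Z(S)D$ onto $U_2D$. These two maps are calculated in $B$ and in $A$,
so they are the same in $G$ as in $X$. In particular $Z_1^{s_2s_1}=Z_2$,
and Lemma~\ref{levi} gives $L_1^{s_2s_1}=L_2$ in $G$.

An automorphism of $\GL_2(q)$ which is trivial on a Borel subgroup is
trivial. So $s_2s_1$ induces the same isomorphism $L_1\to L_2$ in $G$ as in
$X$. Therefore $s_1^{s_2s_1}=s_2$ in $G$, that is, $(s_1s_2)^3=1$. By a
theorem of Tits \cite[II.1.7]{Serre}, $X$ is the sum of $A$, $B$ and the
monomial subgroup $D\rtimes\mathrm{Sym}(3)$, amalgamated along their
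intersections. Hence $G$ is a quotient of $X$. As $A$ embeds in $G$, we
have $G\cong X$.
\end{proof}

\end{document}
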